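\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\triangleleft$}}{\end{proof}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\WL}[1]{#1\text{-}\mathrm{WL}}
\newcommand{\FPR}{\mathrm{FPR}}
\DeclareMathOperator{\Sol}{Sol}
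\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dom}{dom}

\title{Linear algebra completes the Weisfeiler-Leman algorithm\\ on bounded color classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
No fixed dimension of the Weisfeiler-Leman algorithm identifies all graphs with color classes of size at most $4$, and the standard counterexamples encode linear equations over a finite field. We show that, for bounded color classes, linear equations are all that the algorithm is missing. For every $c$ there is a $k$ such that the $k$-dimensional algorithm, extended by solvability tests for linear equations modulo the primes $p\le c$, identifies every graph with $c$-bounded color classes. Nothing is assumed about the groups acting on the color classes.

It follows that rank logic defines a canonization and captures polynomial time on relational structures with $c$-bounded color classes, and that the invertible-map test decides their isomorphism problem in bounded dimension. The same proof shows that cohomological consistency solves the constraint satisfaction problem of every coset template over a finite group. The main tool is a Nullstellensatz of bounded degree for subgroups of prime power index.
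\end{abstract}

\section{Introduction}

The \emph{Weisfeiler-Leman algorithm}~\cite{WL} is the standard combinatorial test for graph isomorphism. Its $k$-dimensional version $\WL{k}$ refines a coloring of the $k$-tuples of vertices until nothing changes, and then compares the colors obtained on two graphs. It \emph{identifies} a graph if it tells that graph apart from all non-isomorphic ones. A fixed dimension suffices for every class with an excluded minor~\cite{GroheMinors} and for graphs whose vertex color classes have size at most $3$~\cite{ImmermanLander}. Cai, F\"urer, and Immerman showed that no fixed dimension suffices for color classes of size $4$~\cite{CFI}.

Graphs with bounded color classes are therefore the basic test case for the limits of the algorithm. Their isomorphism problem is solvable in polynomial time by group-theoretic methods~\cite{Babai,FHL}, but it is not easy to say which of them are identified. Fuhlbr\"uck, K\"obler, and Verbitsky solved this problem for $\WL{2}$ and small color classes~\cite{FKV}. Lichter, Ra\ss mann, and Schweitzer~\cite{LRS} gave polynomial-time algorithms for fixed $k$, both for color classes of size at most $5$ and for bounded color classes with abelian automorphism groups, and they proved that the problem is \textsf{P}-hard. On general graphs with $k$ as part of the input, it is \textsf{EXPTIME}-complete~\cite{OpenAI}.

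As pointed out in~\cite{LRS}, nearly all known hard instances derive from CFI-graphs and multipedes, which are encodings of linear equations. One would like to know whether there is a reason for this. A color class of size $c$ can carry any permutation group of degree $c$. Non-abelian groups, or the interaction of several primes, might create obstructions that linear algebra does not detect.

The same question arises in the search for a logic for polynomial time. The group-theoretic algorithms choose generators and coset representatives, which a logic cannot do. \emph{Rank logic}~\cite{DGHL,GP} instead adds ranks of definable matrices to fixed-point logic with counting, and the \emph{invertible-map test}~\cite{DH} is a corresponding strengthening of $\WL{k}$. Rank logic does not capture polynomial time in general~\cite{Lichter}, and no fixed dimension of the invertible-map test decides isomorphism~\cite{DGL}. In these counterexamples, however, the color classes grow with the dimension. For bounded color classes, the closest capturing results concern Choiceless Polynomial Time and restrict the groups: they cover structures with abelian color classes~\cite{AGGP} and graphs with dihedral or cyclic color classes~\cite{LS}. To our knowledge, it has been open whether rank logic or the invertible-map test handles all bounded color classes.

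Results on linear relaxations point in both directions. Isomorphism for bounded color classes is a constraint satisfaction problem whose constraints are cosets in products of small groups. Berkholz and Grohe showed that the natural hierarchy of linear equations over the integers does not solve such problems at any fixed level~\cite{BG}, and Lichter and Pago proved lower bounds for several stronger algorithms~\cite{LP}. \'O Conghaile's \emph{cohomological consistency} algorithm~\cite{OC} repeatedly discards partial solutions that do not extend to a solution of the linear relaxation. It solves linear equations over finite rings, and it solves the tractable counterexample of~\cite{LP}. Barto, Hadek, and Zhuk showed that relaxations over prime fields handle the dihedral group of order $8$ and the groups $\Z_{p^2}$~\cite{BHZ}. We know of no such result for arbitrary finite groups.

\paragraph*{Contribution.}
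We show that there is no further obstruction. For a set $P$ of primes, let $\WL{k}_P$ be the extension of $\WL{k}$ that also discards a partial isomorphism whenever a certain system of linear equations modulo some $p\in P$ has no solution. This is a modular version of the algorithm of~\cite{OC}; the definition is in Section~\ref{sec:prelim}. We write $P_c$ for the set of primes $p\le c$.

\begin{theorem}\label{thm:identify}
For all $c,r\ge2$ there is a $k$ such that $\WL{k}_{P_c}$ identifies every $r$-ary relational structure with $c$-bounded color classes. In particular, for $r=2$ it identifies every graph with $c$-bounded color classes.
\end{theorem}

\noindent Thus, on bounded color classes, the identification problem of~\cite{LRS} becomes trivial in large enough dimension once linear algebra is added. The method also yields canonical forms without making choices. Let $\FPR_P$ denote rank logic with rank operators for the primes in $P$.

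\begin{theorem}\label{thm:capture}
For every $c\ge2$ and every finite relational vocabulary, $\FPR_{P_c}$ defines a canonization of the structures with $c$-bounded color classes and captures polynomial time on these structures.
\end{theorem}

\begin{corollary}\label{cor:im}
For every $c\ge2$ and every finite relational vocabulary, there is a $k$ such that the $k$-dimensional invertible-map test for the primes in $P_c$ identifies every structure with $c$-bounded color classes.
\end{corollary}

\noindent Both dependencies on $c$ in the corollary are necessary. Every prime is needed for some $c$~\cite{DGP}, and the dimension has to grow with $c$ even if all primes are allowed~\cite{DGL}.

These results follow from a theorem on systems of coset constraints, a class of problems that goes back to Feder and Vardi~\cite{FV}. Informally, a family of partial solutions is \emph{$P$-stable} if each of its members extends, for every $p\in P$, to a solution modulo $p$ of the linear relaxation that uses only members of the family.

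\begin{theorem}\label{thm:csp}
For all $m,r\ge2$ there is a $K$ with the following property. Consider a system of coset constraints of arity at most $r$ over groups of order at most $m$, and let $P$ be a non-empty set of primes containing all prime divisors of the orders of these groups. Then the system has a solution if and only if it has a non-empty $P$-stable family of partial solutions of level $K$.

In particular, for every coset template over a finite group there is a $K$ such that cohomological $K$-consistency solves its constraint satisfaction problem.
\end{theorem}

\noindent The bounds on $k$ and $K$ are computable but very large. They are towers of exponentials whose height depends on $c$ or $m$, respectively.

\paragraph*{Techniques.}
We do not round solutions of the linear relaxation. Instead, we prove a stronger statement that is better suited to induction. Call a function of an assignment \emph{local} if it depends on boundedly many variables. We show that, for a stable family and for every prime $p$, if a sum of local $\F_p$-valued functions vanishes on all solutions, then it can be rewritten as a sum of local functions each of which vanishes on the family. If there were no solution, this would apply to the constant $1$, and stability rules that out.

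The induction factors out normal subgroups of the groups, treating abelian and non-abelian layers separately as in the parallel algorithms for bounded color classes~\cite{Luks,AKV}. To pass through a layer of $q$-groups, we start with all lifts of the solutions of the quotient and impose the constraints one at a time. Each intermediate solution set has index a power of $q$ in the initial one. Hence a Sylow $q$-subgroup acts transitively on its translates, and we use this subgroup in two ways.

In characteristic $q$, the Sylow subgroup acts unipotently on local functions. A finite-difference expansion then gives a Nullstellensatz whose degree does not depend on the number of constraints imposed so far. This is what shows that the next constraint can be imposed. In characteristic $p\ne q$, we average over the Sylow subgroup. This shows that the layer creates no $\F_p$-linear relations that are not already explained locally, which keeps different primes from interfering with each other. Non-abelian layers only identify variables and are handled by a substitution.

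\section{The Weisfeiler-Leman algorithm, coset constraints and rank logic}\label{sec:prelim}

\paragraph*{Preliminaries.}
All structures and groups are finite. A relational structure $\fA$ is \emph{$r$-ary} if its relations have arity at most $r$. Its vertex set $V(\fA)$ is colored with colors from an ordered set, and (partial) isomorphisms preserve colors. It has \emph{$c$-bounded color classes} if each color occurs at most $c$ times. When a structure is the input of a formula, its coloring is given by a total preorder in the vocabulary, whose equivalence classes are the color classes.

A \emph{coset} in a group is a set $Hx$, where $H$ is a subgroup. A non-empty set is a coset if and only if it is closed under $(x,y,z)\mapsto xy^{-1}z$. Homomorphic images, non-empty preimages and non-empty intersections of cosets are cosets. If $Y\subseteq X$ are cosets, then $|X|/|Y|$ is an integer, the \emph{index} of $Y$ in $X$. For a prime $q$, we count $1$ as a power of $q$.

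\paragraph*{The Weisfeiler-Leman algorithm with linear algebra.}
Let $\fA$ and $\fB$ be structures of arity at most $k$, where $k\ge2$. A \emph{position} is a partial isomorphism from $\fA$ to $\fB$ defined on at most $k+1$ vertices. For a set $\cW$ of positions and a prime $p$, consider the following conditions.
\begin{description}
\item[(W)] $\cW$ is closed under restrictions. For every $s\in\cW$ with $|\dom s|\le k$, there is a bijection $\varphi\colon V(\fA)\to V(\fB)$ such that $s\cup\{v\mapsto\varphi(v)\}\in\cW$ for all $v\in V(\fA)$.
\item[(L$_p$)] For every $s\in\cW$, the following system in the unknowns $u(t)$, $t\in\cW$, is solvable over $\F_p$. We require $u(s)=1$, and $u(t)=0$ for all other $t$ with $\dom t=\dom s$. Moreover, whenever $|\dom t|\le k$ and $v\notin\dom t$, we require $u(t)=\sum_{t'}u(t')$, where $t'$ ranges over the extensions of $t$ in $\cW$ with domain $\dom t\cup\{v\}$.
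\end{description}
By the characterization through the bijective pebble game~\cite{CFI,Hella}, $\WL{k}$ distinguishes $\fA$ and $\fB$ if and only if no non-empty set $\cW$ satisfies (W). For a finite set $P$ of primes, we say that $\WL{k}_P$ \emph{distinguishes} $\fA$ and $\fB$ if no non-empty set $\cW$ satisfies (W) and (L$_p$) for all $p\in P$. For fixed $k$ and $P$ this is decided in polynomial time, by starting with all positions and repeatedly deleting those that violate a condition. The restrictions of an isomorphism are never deleted. We say that $\WL{k}_P$ \emph{identifies} $\fA$ if it distinguishes $\fA$ from every non-isomorphic structure.

\paragraph*{Coset constraints.}
Let $A$ be a finite set of \emph{variables}, each with a group $\Gamma_a$. For $S\subseteq A$, we put $\Gamma_S=\prod_{a\in S}\Gamma_a$. The restriction of a tuple $x$ to $S$ is written $x|_S$, and we use the same notation for sets of tuples. A \emph{coset constraint} consists of a \emph{scope} $S\subseteq A$ and a subset of $\Gamma_S$ that is a coset or empty. Its \emph{arity} is $|S|$. A \emph{partial solution} of a system of such constraints is a tuple $t\in\Gamma_T$ that satisfies all constraints whose scope is contained in $T$. For $T=A$, it is a \emph{solution}.

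A \emph{coset template} is a relational structure on a group $\Gamma$ all of whose relations are cosets in powers of $\Gamma$. Every instance of its constraint satisfaction problem is a system of coset constraints with $\Gamma_a=\Gamma$ for all $a$.

\paragraph*{Stable families.}
A \emph{family of level $K$} assigns a set $\cH(S)\subseteq\Gamma_S$ to every $S\subseteq A$ with $|S|\le K$. It is \emph{non-empty} if some $\cH(S)$ is non-empty, and it is a \emph{coset family} if every $\cH(S)$ is a coset. A \emph{$p$-weighting} of $\cH$ is a collection of maps $u_S\colon\Gamma_S\to\F_p$ for $|S|\le K$ such that $u_S$ vanishes outside $\cH(S)$ and
\[
u_S(s)=\sum_{t\in\Gamma_T,\ t|_S=s}u_T(t)\qquad\text{for all } S\subseteq T \text{ with } |T|\le K\text{ and all } s\in\Gamma_S .
\]
It suffices to require this for $|T|=|S|+1$. The weighting is \emph{concentrated on} $s\in\Gamma_S$ if $u_S(s)=1$ and $u_S$ is zero elsewhere. For a non-empty set $P$ of primes, $\cH$ is \emph{$P$-stable} if for every $p\in P$ and every member $s$ of a set $\cH(S)$, there is a $p$-weighting of $\cH$ concentrated on $s$.

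The union of $P$-stable families is $P$-stable. So every system has a greatest $P$-stable family of partial solutions of level $K$. It is obtained from the family of all partial solutions by repeatedly deleting the members for which some weighting is missing.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $\cH$ is $P$-stable of level $K$, then $\cH(T)|_S=\cH(S)$ for all $S\subseteq T$ with $|T|\le K$.
\item The greatest $P$-stable family of partial solutions of level $K$ of a system of coset constraints is empty or a coset family.
\end{enumerate}
\end{lemma}
\begin{proof}
A weighting concentrated on $t\in\cH(T)$ gives weight $1$ to $t|_S$, so $t|_S\in\cH(S)$. A weighting concentrated on $s\in\cH(S)$ gives non-zero weight to some extension of $s$ to $T$, and this extension lies in $\cH(T)$. This proves the first part. In particular, if one of the sets $\cH(S)$ is non-empty, then all are.

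Let $\cH$ be the greatest family, and put $\cH'(S)=\{xy^{-1}z: x,y,z\in\cH(S)\}\supseteq\cH(S)$. These tuples are partial solutions. If $u,v,w$ are $p$-weightings of $\cH$ concentrated on $x,y,z\in\cH(S)$, then
\[
t\longmapsto\sum_{x'y'^{-1}z'=t}u_T(x')\,v_T(y')\,w_T(z')\qquad(t\in\Gamma_T)
\]
is a $p$-weighting of $\cH'$ concentrated on $xy^{-1}z$, because restriction is a homomorphism. Hence $\cH'$ is $P$-stable, and $\cH'=\cH$.
\end{proof}

\paragraph*{Rank logic.}
The logic $\FPR_P$ extends inflationary fixed-point logic with counting by one operator for each $p\in P$. This operator returns the rank over $\F_p$ of a definable matrix whose rows and columns are indexed by tuples~\cite{DGHL,GP}. Besides vertices, formulas have access to an ordered sort of numbers. Every formula can be evaluated in polynomial time. By comparing two ranks, $\FPR_P$ expresses the solvability over $\F_p$ of a definable system of linear equations.

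A logic \emph{defines a canonization} of a class if there are formulas that define, in every structure $\fA$ of the class, an isomorphic copy of $\fA$ on an initial segment of the numbers. It \emph{captures polynomial time} on the class if its sentences define exactly the isomorphism-invariant polynomial-time properties of the structures in the class.

The only fact we need about the invertible-map test is that it refines equivalence in rank logic~\cite{DH,DGP}. For every $\FPR_P$-formula whose free variables are number variables, there is a $k$ such that the formula defines the same relation in any two structures not distinguished by the $k$-dimensional invertible-map test for the primes in $P$.

\section{Functions of low degree on cosets}\label{sec:functions}

Throughout this section, the groups $\Gamma_a$ have order at most $m$, where $m\ge2$, and $\cH$ is a $P$-stable coset family. We always assume that its level is at least as large as the degrees that occur.

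\subsection{Local functions}

Let $p$ be any prime, not necessarily in $P$. We view a function on $\Gamma_S$ as a function on $\Gamma_A$ that depends only on the coordinates in $S$. A function $\Gamma_A\to\F_p$ has \emph{degree at most $d$} if it is a sum of functions each of which depends on at most $d$ coordinates. For $s\in\Gamma_S$, let $\one_s$ be the indicator function of $\{x: x|_S=s\}$. We define
\[
I_d=I_d^p(\cH)=\operatorname{span}_{\F_p}\{\one_t : |T|\le d,\ t\in\Gamma_T\setminus\cH(T)\}.
\]
So $I_d$ consists of the sums of functions that depend only on some set $T$ with $|T|\le d$ and vanish on $\cH(T)$. A product $\one_t\one_s$ is either zero or the indicator function of a common extension of $t$ and $s$. By Lemma~\ref{lem:basic}, an extension of a non-member of $\cH$ is a non-member. Hence
\begin{equation}\label{eq:ideal}
f\in I_d\ \text{ and }\ g\text{ of degree at most }e\quad\Longrightarrow\quad fg\in I_{d+e}.
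\end{equation}
The next lemma is the way in which the linear equations enter the proof.

\begin{lemma}\label{lem:sound}
If $p\in P$, $|S|\le d$ and $s\in\cH(S)$, then $\one_s\notin I^p_d(\cH)$. In particular, the constant function $1$ is not in $I^p_d(\cH)$.
\end{lemma}
\begin{proof}
Let $u$ be a $p$-weighting concentrated on $s$. Call a tuple \emph{basic} if none of its entries is the identity. The functions $\one_t$ for basic $t$ form a tensor product basis of the functions on $\Gamma_A$, and those with at most $d$ entries form a basis of the functions of degree at most $d$. Define a linear form $\Lambda$ on the latter space by $\Lambda(\one_t)=u_T(t)$ for basic $t\in\Gamma_T$.

The same formula then holds for all $t\in\Gamma_T$ with $|T|\le d$, by induction on the number of identity entries. Indeed, if $t_a=1$, then $\one_t=\one_{t|_{T\setminus\{a\}}}-\sum_{t'}\one_{t'}$, where $t'$ ranges over the tuples that differ from $t$ exactly at $a$, and $u$ satisfies the corresponding equation. Thus $\Lambda$ vanishes on $I_d$, while $\Lambda(\one_s)=1$. The constant $1$ is the case $S=\emptyset$.
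\end{proof}

In the rest of the section we consider cosets $Y\subseteq X$ in $\Gamma_A$ whose index is a power of a prime $q$. Multiplying $X$, $Y$ and all sets $\cH(S)$ from the right by the inverse of an element of $Y$, and translating functions accordingly, preserves degrees and the spaces $I_d$. So in the proofs we may assume that $X=G$ and $Y=H$ are subgroups of $\Gamma_A$. We then fix a Sylow $q$-subgroup $R$ of $G$. Since $R$ and $H$ have coprime indices in $G$,
\begin{equation}\label{eq:sylow}
G=RH .
\end{equation}

\subsection{The characteristic divides the index}

We first record that $q$-groups act on local functions in characteristic $q$ with bounded nilpotency index.

\begin{lemma}\label{lem:nilpotent}
Let $R\le\Gamma_A$ be a $q$-group and $J\subseteq\F_q[R]$ the ideal spanned by the elements $\rho-1$ for $\rho\in R$. If $|S|\le d$, then the image of $J^{d(m-1)+1}$ in $\F_q[\Gamma_S]$ is zero.
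\end{lemma}
\begin{proof}
A $q$-group acts trivially on all of its simple modules over $\F_q$. So $V_a=\F_q[\Gamma_a]$, with $R$ acting by left multiplication, has a chain of submodules $V_a=V_a^0\supseteq\dots\supseteq V_a^m=0$ with trivial action on the quotients. In $\F_q[\Gamma_S]=\bigotimes_{a\in S}V_a$, let $V^j$ be the sum of the spaces $\bigotimes_aV_a^{j_a}$ with $\sum_aj_a\ge j$. Then $JV^j\subseteq V^{j+1}$ and $V^{d(m-1)+1}=0$. Thus $J^{d(m-1)+1}$ annihilates $\F_q[\Gamma_S]$, and in particular its identity element.
\end{proof}

For $\ell\ge1$, we put
\[
\ell^*=\ell\,(\ell m)^{\ell m}.
\]
The point of the following Nullstellensatz is that its degree bound is independent of the number of variables and of the number of constraints.

\begin{lemma}\label{lem:same}
Let $X\subseteq\Gamma_A$ be a coset and $\cS$ a collection of subsets of $A$ of size at most $\ell$. Assume that
\[
Y=\{x\in X: x|_S\in\cH(S)\text{ for all }S\in\cS\}
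\]
is non-empty and that its index in $X$ is a power of $q$. Then every function $\Gamma_A\to\F_q$ of degree at most $\ell$ that vanishes on $Y$ is congruent modulo $I^q_{\ell^*}(\cH)$ to a function of degree at most $\ell^*$ that vanishes on $X$.
\end{lemma}
\begin{proof}
Let $X=G$, $Y=H$ and $R$ be as above, and let $J$ be as in Lemma~\ref{lem:nilpotent}. For $S\in\cS$, the coset $\cH(S)$ now contains the identity and is a subgroup. Let
\[
M=\bigoplus_{S\in\cS}\F_q[\Gamma_S/\cH(S)]
\]
be the sum of the permutation modules on left cosets, and let $v\in M$ be the vector whose $S$-component is the trivial coset $\cH(S)$. For $x\in\Gamma_A$ put $\delta(x)=xv-v$. Then
\[
\delta(xy)=\delta(x)+x\,\delta(y),\qquad H=\{x\in G:\delta(x)=0\},\qquad\delta(xh)=\delta(x)\ \text{ for }h\in H.
\]
Every coordinate of $\delta$ depends only on one set $S\in\cS$ and vanishes on $\cH(S)$. Hence $\lambda\circ\delta\in I_\ell$ for every linear form $\lambda$ on $M$.

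Put $M_j=J^jM$ and $Y_j=\{x\in G:\delta(x)\in M_j\}$. By Lemma~\ref{lem:nilpotent} we have $M_{\ell m}=0$. Therefore
\[
G=Y_0\supseteq Y_1\supseteq\dots\supseteq Y_{\ell m}=H.
\]
The lemma follows by applying the next claim $\ell m$ times, starting with $d=\ell$.

\begin{claim}
If $f$ has degree at most $d\ge1$ and vanishes on $Y_{j+1}$, then there is a function $f'$ of degree at most $d\ell m$ that vanishes on $Y_j$ and satisfies $f'-f\in I_{d\ell m}$.
\end{claim}
\begin{claimproof}
The set $R_j=R\cap Y_j$ is a subgroup, because $M_j$ is $R$-invariant. Since $R$ acts trivially on $M_j/M_{j+1}$, the map $\delta$ induces a homomorphism $R_j\to M_j/M_{j+1}$ with kernel $R_{j+1}$. Choose $h_1,\dots,h_n\in R_j$ whose images form a basis of the image of this homomorphism. Choose linear forms $\lambda_1,\dots,\lambda_n$ on $M$ that vanish on $M_{j+1}$ and satisfy $\lambda_i(\delta(h_i))=-1$ and $\lambda_i(\delta(h_{i'}))=0$ for $i'\ne i$. Put $t_i=\lambda_i\circ\delta\in I_\ell$. Reading the values of $t_i$ as integers in $\{0,\dots,q-1\}$, we define for all $x\in\Gamma_A$
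\[
\sigma(x)=h_1^{t_1(x)}\cdots h_n^{t_n(x)}\in R_j\qquad\text{and}\qquad f'(x)=f\bigl(\sigma(x)\,x\bigr).
\]

Let $x\in Y_j$. By~\eqref{eq:sylow} we can write $x=\rho h$ with $\rho\in R$ and $h\in H$. Then $\delta(\rho)=\delta(x)$, so $\rho\in R_j$. By the choice of the $\lambda_i$, we have $\delta(\rho)\equiv-\sum_it_i(x)\delta(h_i)$ modulo $M_{j+1}$. Hence $\sigma(x)\rho\in R_{j+1}$ and $\sigma(x)x\in Y_{j+1}$. This shows that $f'$ vanishes on $Y_j$.

It remains to expand $f'$. For $w=\sum_\rho w_\rho\rho\in\F_q[R]$, let $f^w(x)=\sum_\rho w_\rho f(\rho x)$. This function has degree at most $d$, and it is zero for $w\in J^{d(m-1)+1}$ by Lemma~\ref{lem:nilpotent}. For $e\in\{0,\dots,q-1\}^n$, put $|e|=\sum_ie_i$ and $w(e)=(h_1-1)^{e_1}\cdots(h_n-1)^{e_n}\in J^{|e|}$. Applying the binomial theorem to each factor of $\sigma(x)$, we get
\[
\sigma(x)=\sum_e\ \prod_{i=1}^n\binom{t_i(x)}{e_i}\,w(e)\qquad\text{in }\F_q[R].
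\]
Consequently,
\[
f'=f+\sum_{1\le|e|\le d(m-1)}\ \prod_{i=1}^n\binom{t_i}{e_i}\cdot f^{w(e)} .
\]
For $1\le e_i<q$, the binomial coefficient $\binom{t_i}{e_i}$ is a polynomial in $t_i$ over $\F_q$ of degree $e_i$ without constant term. By~\eqref{eq:ideal}, each summand therefore lies in $I_{\ell|e|+d}$. Finally, $\ell d(m-1)+d\le d\ell m$.
\end{claimproof}
\end{proof}

\subsection{The characteristic is coprime to the index}

In any other characteristic, the restrictions of $Y$ to small sets of variables already account for everything that distinguishes $Y$ from $X$.

\begin{lemma}\label{lem:coprime}
Let $Y\subseteq X$ be cosets in $\Gamma_A$ whose index is a power of $q$, and assume that $Y|_T=\cH(T)$ for all $T$ with $|T|\le2k$. Let $p\ne q$ be a prime. Then every function $\Gamma_A\to\F_p$ of degree at most $k$ that vanishes on $Y$ is congruent modulo $I^p_{3k}(\cH)$ to a function of degree at most $3k$ that vanishes on $X$.
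\end{lemma}
\begin{proof}
Again let $X=G$, $Y=H$ and $R$ be as above, and put $U=R\cap H$. By~\eqref{eq:sylow}, the index of $U$ in $H$ equals that of $R$ in $G$. So $U$ is a Sylow $q$-subgroup of $H$. For every $T$, its image $U|_T$ is a Sylow $q$-subgroup of $H|_T$ contained in the $q$-group $R|_T\cap H|_T$. Hence
\begin{equation}\label{eq:local}
U|_T=R|_T\cap H|_T .
\end{equation}
Let $\cJ_d$ be the sum of $I_d$ and the space of functions of degree at most $d$ that vanish on $G$. The spaces $\cJ_d$ also satisfy~\eqref{eq:ideal}. We have to show that the given function $f$ lies in $\cJ_{3k}$.

Since $p\ne q$, we can take means in $\F_p$ over sets whose size is a power of $q$. For a subgroup $U'\le U$, let $(E_{U'}\varphi)(x)$ be the mean of $\varphi(\rho x)$ over $\rho\in U'$. The operator $E_{U'}$ is linear. It preserves the property of depending only on a given set of coordinates, and the property of vanishing on $H$.

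\begin{claim}\label{clm:average}
If $\varphi$ has degree at most $2k$ and vanishes on $H$, then $E_U\varphi\in\cJ_{2k}$.
\end{claim}
\begin{claimproof}
Write $\varphi=\sum_{|T|\le2k}\varphi_T$ with $\varphi_T\colon\Gamma_T\to\F_p$. For $x\in G$ and $y\in G|_T$, let
\[
D(x)=\{\rho\in R:\rho x\in H\},\qquad D_T(y)=\{\rho\in R|_T:\rho y\in H|_T\}.
\]
By~\eqref{eq:sylow}, $D(x)$ is non-empty and thus a right coset of $U$. The set $D_T(x|_T)$ contains $D(x)|_T$ and is a right coset of $R|_T\cap H|_T$. So~\eqref{eq:local} gives $D_T(x|_T)=D(x)|_T$.

Define $\psi_T(y)$ as the mean of $\varphi_T(\rho y)$ over $\rho\in D_T(y)$ for $y\in G|_T$, and as zero for all other $y\in\Gamma_T$. All fibers of the restriction map $D(x)\to D_T(x|_T)$ have the same size. Thus, for $x\in G$, the value $\sum_T\psi_T(x|_T)$ is the mean of $\varphi(\rho x)$ over $\rho\in D(x)$, which is zero. So $\sum_T\psi_T$ vanishes on $G$.

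For $y\in H|_T=\cH(T)$ we have $D_T(y)=U|_T$, and therefore $\psi_T(y)=(E_U\varphi_T)(y)$. It follows that $E_U\varphi-\sum_T\psi_T\in I_{2k}$.
\end{claimproof}

We now remove the averaging. Let $S_1,\dots,S_n$ be the subsets of $A$ of size at most $k$, and let $U_i=\{\rho\in U:\rho|_{S_i}=1\}$. For every function $g$ we have
\[
E_{U_i}g=[U:U_i]\sum_{s\in\Gamma_{S_i}}\one_s\cdot E_U(\one_s\,g),
\]
because $x$ and $\rho x$ have the same restriction to $S_i$ exactly if $\rho\in U_i$. If $g$ has degree at most $k$ and vanishes on $H$, then Claim~\ref{clm:average} applies to each $\one_sg$, and so $E_{U_i}g\in\cJ_{3k}$.

Put $f_0=f$ and $f_i=f_{i-1}-E_{U_i}f_{i-1}$. Every $f_i$ has degree at most $k$ and vanishes on $H$. The operator $E_{U_i}$ fixes all functions that depend only on $S_i$. Hence the part of $f$ that depends on $S_i$ is annihilated in step $i$, and $f_n=0$. We conclude that $f=\sum_{i=1}^nE_{U_i}f_{i-1}\in\cJ_{3k}$.
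\end{proof}

\section{Solving coset constraints}\label{sec:csp}

We keep the bound $m$ on the group orders, and from now on $P$ contains all prime divisors of these orders. A $P$-stable coset family $\cH$ is \emph{reduced} if $\cH(\{a\})=\Gamma_a$ for all $a\in A$. Let
\[
\Sol_k(\cH)=\{x\in\Gamma_A: x|_S\in\cH(S)\text{ for all }S\text{ with }|S|\le k\}.
\]
For $k\le K$, a family $\cH$ of level at least $K$ is \emph{$(k,K)$-complete} if, for every prime $p$, every function $\Gamma_A\to\F_p$ of degree at most $k$ that vanishes on $\Sol_k(\cH)$ lies in $I^p_K(\cH)$. In this case $\Sol_k(\cH)$ is non-empty by Lemma~\ref{lem:sound}, and hence a coset. Our goal is the following statement.

\begin{proposition}\label{prop:complete}
For all $m\ge2$ and $k\ge1$ there is a $K$ such that every reduced family of level at least $K$ over groups of order at most $m$ is $(k,K)$-complete.
\end{proposition}

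\subsection{Lifting from a quotient}

Let $\cH$ be reduced, and let $N_a$ be a normal subgroup of $\Gamma_a$ for each $a\in A$. We put $N_S=\prod_{a\in S}N_a$, and a bar denotes the image modulo these subgroups. The sets $\overline{\cH(S)}$ form the \emph{quotient family} $\overline\cH$ over the groups $\overline\Gamma_a=\Gamma_a/N_a$. Summing a weighting of $\cH$ over the fibers of the quotient maps gives a weighting of $\overline\cH$. So $\overline\cH$ is again reduced.

For the next three lemmas, we fix $k\ge1$ and put $\ell=2k$. Note that $\ell^*\ge3k$. We assume that
\begin{equation}\label{eq:hyp}
\overline\cH\text{ is }(\ell^*,K')\text{-complete, and the level of }\cH\text{ is at least }K=K'+\ell^*.
\end{equation}
The set of all lifts
\[
X=\{x\in\Gamma_A:\overline x\in\Sol_{\ell^*}(\overline\cH)\}
\]
is then a coset.

\begin{lemma}\label{lem:lift}
For every prime $p$, every function $f\colon\Gamma_A\to\F_p$ of degree at most $\ell^*$ that vanishes on $X$ lies in $I^p_K(\cH)$.
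\end{lemma}
\begin{proof}
Using coset representatives, identify each $\Gamma_a$ as a set with $\overline\Gamma_a\times N_a$, and write $x=(\overline x,z)$ with $z\in N_A$. The functions $\one_\nu$ for basic tuples $\nu$ form a basis of the functions on $N_A$, as in the proof of Lemma~\ref{lem:sound}. Expanding each local summand of $f$ in this basis gives
\[
f(\overline x,z)=\sum_\nu\one_\nu(z)\,f_\nu(\overline x),
\]
where every $\nu$ has at most $\ell^*$ entries and every $f_\nu$ has degree at most $\ell^*$. For $\overline x\in\Sol_{\ell^*}(\overline\cH)$, the left-hand side vanishes for all $z$, so all $f_\nu(\overline x)$ vanish. By~\eqref{eq:hyp}, we get $f_\nu\in I_{K'}(\overline\cH)$. No lift of a tuple outside $\overline\cH(T)$ lies in $\cH(T)$, so $x\mapsto f_\nu(\overline x)$ belongs to $I_{K'}(\cH)$. Now apply~\eqref{eq:ideal}.
\end{proof}

\subsection{Layers of prime power order}

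\begin{lemma}\label{lem:qlayer}
Assume~\eqref{eq:hyp}, and let all $N_a$ be $q$-groups for one prime $q\in P$. Then $\cH$ is $(k,K)$-complete.
\end{lemma}
\begin{proof}
Let $S_1,\dots,S_n$ be the subsets of $A$ of size at most $\ell$. Put $X_0=X$ and
\[
X_i=\{x\in X_{i-1}:x|_{S_i}\in\cH(S_i)\}.
\]
We prove the following three statements by induction on $i$.
\begin{enumerate}
\item[(a)] $X_i$ is non-empty, and its index in $X$ is a power of $q$.
\item[(b)] Every $\F_q$-valued function of degree at most $\ell$ that vanishes on $X_i$ lies in $I^q_K(\cH)$.
\item[(c)] $\cH(S)\subseteq X_i|_S$ for all $S$ with $|S|\le\ell$.
\end{enumerate}
Statement (a) is clear for $i=0$. For every $i$, it implies (b) by Lemma~\ref{lem:same} with $\cS=\{S_1,\dots,S_i\}$, followed by Lemma~\ref{lem:lift}. Next, (b) implies (c). Indeed, if $s\in\cH(S)$ were not in $X_i|_S$, then $\one_s$ would vanish on $X_i$ and lie in $I^q_K(\cH)$, contrary to Lemma~\ref{lem:sound}.

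It remains to derive (a) for $i+1$ from (a) and (c) for $i$. Let $S=S_{i+1}$. By (c) and the definition of $X$, we have a chain of cosets
\[
\cH(S)\ \subseteq\ X_i|_S\ \subseteq\ N_S\,\cH(S).
\]
So $X_{i+1}$ is non-empty. All fibers of the restriction map $X_i\to X_i|_S$ have the same size, and hence the index of $X_{i+1}$ in $X_i$ equals that of $\cH(S)$ in $X_i|_S$. This number divides the index of $\cH(S)$ in $N_S\cH(S)$, which divides $|N_S|$ and is a power of $q$. This completes the induction.

Put $Y=X_n$. Then $Y\subseteq\Sol_k(\cH)$, and by (c) we have $Y|_T=\cH(T)$ for all $T$ with $|T|\le 2k$. Let $f\colon\Gamma_A\to\F_p$ have degree at most $k$ and vanish on $\Sol_k(\cH)$, hence on $Y$. If $p=q$, then $f\in I^p_K(\cH)$ by (b). If $p\ne q$, the same follows from (a), Lemma~\ref{lem:coprime} and Lemma~\ref{lem:lift}.
\end{proof}

\subsection{Non-abelian layers}

The next proof uses the familiar commutator argument behind the fact that subdirect products of non-abelian simple groups are products of diagonals.

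\begin{lemma}\label{lem:nonabelian}
Assume~\eqref{eq:hyp}, and let each $N_a$ be trivial or a non-abelian minimal normal subgroup of $\Gamma_a$. Then $\cH$ is $(k,K)$-complete.
\end{lemma}
\begin{proof}
For $|T|\le2k$, let $H_T=\{xy^{-1}:x,y\in\cH(T)\}$ be the subgroup of which $\cH(T)$ is a right coset. By Lemma~\ref{lem:basic}, the restriction maps between these groups are surjective, and $H_{\{a\}}=\Gamma_a$.

Let $B=\{a\in A:N_a\ne1\}$. For $a\in B\cap T$, we say that a normal subgroup $L$ of $H_T$ \emph{covers} $a$ if its projection to $\Gamma_a$ contains $N_a$. This projection is normal in $\Gamma_a$. So if $L$ does not cover $a$, the projection meets $N_a$ trivially. If $L$ and $L'$ cover $a$, then so does $L\cap L'$, because it contains $[L,L']$ and $[N_a,N_a]=N_a$.

For $b\in T$, consider the normal subgroups
\[
L_b=\{h\in H_T:h_b=1\}\qquad\text{and}\qquad L_b^+=\{h\in H_T:h_b\in N_b\}.
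\]
By surjectivity of the restriction maps, whether they cover $a$ does not depend on the choice of $T\supseteq\{a,b\}$. Choose an inclusion-maximal set $B_0\subseteq B$ such that every $a\in B_0$ is covered by $L_b^+$ for all $b\in A$ and by $L_b$ for all $b\in B_0\setminus\{a\}$. For $x_a\in\Gamma_a$, define
\[
x_a'=\begin{cases}x_a&\text{if }a\in B_0,\\ \overline{x}_a&\text{otherwise.}\end{cases}
\]

\begin{claim}\label{clm:determined}
For every $a\in A$, there are a variable $\beta(a)\in A$ and a map $\varphi_a$ such that $x_a=\varphi_a(x'_a,x'_{\beta(a)})$ for all $x\in\cH(\{a,\beta(a)\})$.
\end{claim}
\begin{claimproof}
If $a\notin B$ or $a\in B_0$, then $x_a'$ determines $x_a$. Let $a\in B\setminus B_0$. By maximality of $B_0$, one of the following holds.
\begin{enumerate}
\item[(i)] For some $b\in A$, the group $L_b^+$ does not cover $a$.
\item[(ii)] For some $b\in B_0$, the group $L_b$ does not cover $a$.
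\item[(iii)] For some $b\in B_0$, the group $L_a$ does not cover $b$.
\end{enumerate}
We show that (iii) implies (ii). Work in $H=H_{\{a,b\}}\le\Gamma_a\times\Gamma_b$, and suppose that $L_b$ covers $a$. Then $N_a\times1\subseteq H$. Since $b\in B_0$, the group $L_a^+$ covers $b$, so for every $z\in N_b$ there is a $z'\in N_a$ with $(z',z)\in H$. It follows that $1\times N_b\subseteq H$. Thus $L_a$ covers $b$, contrary to (iii).

Take $\beta(a)=b$ as in (i) or (ii). Suppose that $x,y\in\cH(\{a,b\})$ satisfy $x_a'=y_a'$ and $x_b'=y_b'$. Then $h=xy^{-1}$ has $h_a\in N_a$. Moreover, $h\in L_b^+$ in case (i) and $h\in L_b$ in case (ii). As this group does not cover $a$, we get $h_a=1$, that is, $x_a=y_a$.
\end{claimproof}

Extend the maps $\varphi_a$ arbitrarily to all arguments, and define $\Phi\colon\Gamma_A\to\Gamma_A$ by $\Phi(x)_a=\varphi_a(x_a',x'_{\beta(a)})$. For $|S|\le k$, put $S^+=S\cup\beta(S)$, a set of size at most $2k$. Then $\Phi(x)|_S$ depends only on the values $x'_a$ for $a\in S^+$, and it equals $x|_S$ whenever $x|_{S^+}\in\cH(S^+)$.

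\begin{claim}\label{clm:phi}
$\Phi(X)\subseteq\Sol_k(\cH)$.
\end{claim}
\begin{claimproof}
Let $x\in X$, $|S|\le k$ and $T=S^+$. By the definition of $X$, there is a $t\in\cH(T)$ with $\overline t=\overline x|_T$. For $a\in T\cap B_0$, intersect the groups $L_b^+$ for $b\in T$ and the groups $L_b$ for $b\in(T\cap B_0)\setminus\{a\}$. The intersection covers $a$. So it contains an element $h$ with $h_a=x_at_a^{-1}$. Replacing $t$ by $ht$ achieves $t_a=x_a$, and it changes neither $\overline t$ nor the other coordinates in $B_0$.

After doing this for all $a\in T\cap B_0$, we have $t\in\cH(T)$ and $t'_a=x'_a$ for all $a\in T$. Hence $\Phi(x)|_S=t|_S\in\cH(S)$.
\end{claimproof}

Now let $f=\sum_{|S|\le k}f_S$ vanish on $\Sol_k(\cH)$, where $f_S$ depends only on $S$. The function $f\circ\Phi$ has degree at most $2k$ and vanishes on $X$ by Claim~\ref{clm:phi}. So it lies in $I_K(\cH)$ by Lemma~\ref{lem:lift}. Each difference $f_S-f_S\circ\Phi$ depends only on $S^+$ and vanishes on $\cH(S^+)$. Hence $f-f\circ\Phi\in I_{2k}(\cH)$, and $f\in I_K(\cH)$.
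\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Proposition~\ref{prop:complete}]
Call the passage from a reduced family to a quotient family a \emph{step} if the subgroups $N_a$ are as in Lemma~\ref{lem:qlayer} or as in Lemma~\ref{lem:nonabelian}. Note that the latter allows all $N_a$ to be trivial.

A \emph{round} consists of $|P_m|+1$ steps. First, for each prime $q\le m$ in turn, we factor out the largest normal $q$-subgroup of every group. If one of these subgroups is non-trivial, then $q\in P$. Then we factor out one non-abelian minimal normal subgroup of every group that has one. An abelian minimal normal subgroup has prime power order. So every non-trivial group is replaced by a proper quotient in each round, and all groups are trivial after $j_0=(|P_m|+1)\lfloor\log_2m\rfloor$ steps.

Define $K_0(k)=k$ and $K_{j+1}(k)=K_j\bigl((2k)^*\bigr)+(2k)^*$. We claim that a reduced family of level at least $K_j(k)$ whose groups become trivial after $j$ steps is $(k,K_j(k))$-complete. For $j=0$, we have $\Sol_k(\cH)=\Gamma_A$, so only the zero function vanishes on $\Sol_k(\cH)$. For the inductive step, the induction hypothesis applied to the first quotient gives~\eqref{eq:hyp} with $K'=K_j((2k)^*)$, and we apply Lemma~\ref{lem:qlayer} or Lemma~\ref{lem:nonabelian}. Thus $K=K_{j_0}(k)$ is as required.
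\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
Take $K$ from Proposition~\ref{prop:complete} for $m$ and $k=r$. The restrictions of a solution form a non-empty $P$-stable family.

Conversely, assume that the greatest $P$-stable family $\cH$ of partial solutions of level $K$ is non-empty. By Lemma~\ref{lem:basic}, it is a coset family, and each $\cH(S)$ is contained in $\prod_{a\in S}\cH(\{a\})$. After a right translation in each coordinate, every $\cH(\{a\})$ is a subgroup of $\Gamma_a$. We replace $\Gamma_a$ by this subgroup. Its order is still at most $m$, and its prime divisors are still in $P$. Now $\cH$ is reduced, and hence $(r,K)$-complete. So $\Sol_r(\cH)$ is non-empty. Undoing the translation, we get a tuple whose restrictions to at most $r$ variables are all partial solutions. This tuple is a solution.

Finally, cohomological $K$-consistency~\cite{OC} accepts every solvable instance. It accepts only if there is a non-empty family of partial solutions of level $K$ in which every member has an integer-valued weighting concentrated on it. Reducing these weightings modulo primes shows that the family is $P$-stable for every $P$. So for a coset template, every accepted instance has a solution.
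\end{proof}

\section{Identification and canonization}\label{sec:logic}

We now return to structures with bounded color classes. Fix $c,r\ge2$, and let $K$ be the level given by Theorem~\ref{thm:csp} for $m=c!$ and $r$. We may assume $K\ge r$. The prime divisors of $c!$ are the primes in $P_c$. The variables of our constraint systems will be the colors. We write $C_a$ for the color class of $\fA$ with color $a$, and $C_S=\bigcup_{a\in S}C_a$.

\begin{proof}[Proof of Theorem~\ref{thm:identify}]
Let $k=cK$. Let $\fA$ be an $r$-ary structure with $c$-bounded color classes, and assume that a non-empty set $\cW$ of positions between $\fA$ and a structure $\fB$ satisfies (W) and (L$_p$) for all $p\in P_c$. Condition (W) for the empty position gives a color-preserving bijection. So we may assume that $\fA$ and $\fB$ have the same vertices and the same color classes.

Put $\Gamma_a=\Sym(C_a)$. For every set $S$ of at most $r$ colors, we impose the constraint that the tuple in $\Gamma_S$ is an isomorphism from $\fA[C_S]$ to $\fB[C_S]$. The set of these isomorphisms is a coset or empty. Since all relations have arity at most $r$, the solutions of this system are the isomorphisms from $\fA$ to $\fB$.

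For $|S|\le K$, let $\cH(S)\subseteq\Gamma_S$ be the set of positions in $\cW$ with domain $C_S$. These are partial solutions, and $\cH(\emptyset)$ is non-empty. Take a solution $u$ of the system in (L$_p$) for $s\in\cH(S)$, and extend it by zero outside $\cW$. Because $\cW$ is closed under restrictions, the sum equations remain valid. Applying them one vertex at a time shows that the values of $u$ on the sets $\Gamma_T$ form a $p$-weighting of $\cH$ concentrated on $s$. Thus $\cH$ is $P_c$-stable, and $\fA\cong\fB$ by Theorem~\ref{thm:csp}.
\end{proof}

To obtain a canonization, we fix the image of the structure one piece at a time and use Theorem~\ref{thm:csp} to test whether the pieces fit together. This scheme is also used in~\cite{AGGP,LS}, where the difficulty likewise lies in defining the test.

\begin{proof}[Proof of Theorem~\ref{thm:capture}]
Let $r\ge2$ bound the arities in the vocabulary, and let $C_1,\dots,C_n$ be the color classes of $\fA$ in the given order. Partition the first $|V(\fA)|$ numbers into consecutive intervals $D_1,\dots,D_n$ with $|D_a|=|C_a|$. For a set $S$ of colors, put $D_S=\bigcup_{a\in S}D_a$. A \emph{labeling} of $S$ is a bijection $C_S\to D_S$ that maps each $C_a$ to $D_a$. For a structure $\fD$ on $D_S$, let $\mathrm{Iso}(S,\fD)$ be the set of labelings of $S$ that are isomorphisms from $\fA[C_S]$ to $\fD$.

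Fixing one labeling of each color identifies the labelings of $S$ with $\prod_{a\in S}\Sym(D_a)$. It turns every set $\mathrm{Iso}(S,\fD)$ into a coset constraint. So Theorem~\ref{thm:csp} applies to systems of such constraints with $|S|\le r$. The notions of partial solution, weighting and stable family refer only to restrictions of labelings and not to the group operation. They are therefore independent of the labelings we fixed, and no choice is needed to define them.

Let $S_1,S_2,\dots$ be the sets of at most $r$ colors in lexicographic order. Define $\fD_j$ as the lexicographically least structure on $D_{S_j}$ for which the system
\begin{equation}\label{eq:system}
\mathrm{Iso}(S_1,\fD_1),\ \dots,\ \mathrm{Iso}(S_j,\fD_j)
\end{equation}
has a solution. Such a structure exists, since we can take the image of $\fA[C_{S_j}]$ under a solution of the previous system. A solution of the final system is an isomorphism from $\fA$ onto the union of all $\fD_j$. It remains to define this union in $\FPR_{P_c}$.

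The intervals $D_a$ and the order of the sets $S_j$ are definable with counting. We encode a labeling of at most $K$ colors by a $cK$-tuple of vertices: list the vertices in the order of their labels, and pad by repeating the last one. The empty labeling is marked by an additional numerical flag. The set of codes and the restriction relation between labelings are first-order definable. If $\fD_1,\dots,\fD_j$ are given as relations on numbers, then the partial solutions of~\eqref{eq:system} on at most $K$ colors are definable as well.

Given a family $\cH$ of such labelings as a relation, and a member $s$ as a parameter, the existence of a $p$-weighting concentrated on $s$ is a system of linear equations over $\F_p$. Its unknowns are the members of $\cH$, its equations are indexed by tuples of bounded length, and its coefficients $0,1,-1$ are definable. Its solvability is therefore expressible for every $p\in P_c$. An inflationary fixed point that collects the deleted labelings now defines the greatest $P_c$-stable family of partial solutions. By Theorem~\ref{thm:csp}, this family is non-empty if and only if~\eqref{eq:system} has a solution.

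The number of candidates for $\fD_j$ is bounded in terms of $c$ and the vocabulary. So one formula can test all of them and select the least one that passes. An outer inflationary fixed point that adds the pair $(S_j,\fD_j)$ in stage $j$ defines the canonization.

By the Immerman--Vardi theorem~\cite{Immerman,Vardi}, every polynomial-time property of the resulting ordered copy is definable in fixed-point logic. Conversely, every $\FPR_{P_c}$-sentence can be evaluated in polynomial time. Hence $\FPR_{P_c}$ captures polynomial time on structures with $c$-bounded color classes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:im}]
Choose $k$ large enough for the finitely many formulas defining the canonization and for the first-order sentence stating that the preorder is total and has classes of size at most $c$. If the $k$-dimensional invertible-map test does not distinguish $\fB$ from a structure $\fA$ with $c$-bounded color classes, then $\fB$ also has $c$-bounded color classes, and the formulas define the same ordered copy in both structures. So $\fA\cong\fB$.
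\end{proof}

\section{Conclusion}

On structures with $c$-bounded color classes, local consistency and linear equations modulo the primes up to $c$ suffice to decide isomorphism, and rank logic captures polynomial time. In this sense the linear-algebraic nature of the CFI-graphs is typical of all hard instances for the Weisfeiler-Leman algorithm with bounded color classes, including those with non-abelian or non-solvable groups.

Our bound on the dimension comes from iterating the map $\ell\mapsto\ell^*$ and is unlikely to be close to the truth. It would be interesting to know whether a dimension polynomial in $c$ suffices. The proof also says nothing about unbounded color classes, where prime fields are not enough~\cite{DGL}. One may ask whether equations over the integers identify all graphs of bounded degree in bounded dimension, or even all graphs in polylogarithmic dimension. Our approach would require a version of Lemma~\ref{lem:same} over the rings $\Z_{q^e}$ whose degree bound grows slowly with the size of the orbits. Finally, we do not know whether Theorem~\ref{thm:csp} extends from coset templates to all templates with a Maltsev polymorphism, where there are no Sylow subgroups to use.

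\end{document}
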